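\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
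\newcommand{\ip}[1]{\langle #1\rangle}

\title[Higher property (T) for mapping class groups]{Higher property (T) for mapping class groups and finite covers of Torelli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a stable range the mapping class group has no cohomology with coefficients in any unitary representation without invariant vectors, of finite or infinite dimension. That is, it has Bader and Sauer's property $(T_k)$ once the genus is large. We deduce that every finite-index subgroup of the Torelli group has the rational homology of the Torelli group, in a range independent of the subgroup. We also determine the stable cohomology of the mapping class group with coefficients in the $L^2$-cohomology of every invariant regular cover of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Mod_{g,p}^b$ for the pure mapping class group of an oriented surface $\Sigma_{g,p}^b$ of genus $g$ with $p$ punctures and $b$ boundary circles. Indices equal to zero are dropped. The Torelli group $\cI_g$ is defined by the exact sequence
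\[1\longrightarrow \cI_g\longrightarrow \Mod_g\longrightarrow \Sp_{2g}(\Z)\longrightarrow 1.\]
This paper is about the cohomology of $\Mod_{g,p}^b$ with infinite-dimensional coefficients, and about its consequences for $\cI_g$.

\subsection{Stable cohomology}
Harer \cite{HarerStability} showed that $\HH^k(\Mod_g^b)$ is independent of $g$ and $b$ for $g\gg k$, and Madsen--Weiss \cite{MadsenWeiss} computed it over $\Q$. For the Torelli group, the first homology is due to Johnson \cite{Johnson} and the second rational homology to Minahan--Putman \cite{MP2}. Gaifullin \cite{Gaifullin} then proved that $\HH_k(\cI_g;\Q)$ is a finite-dimensional algebraic representation of $\Sp_{2g}(\Z)$ for $k\le g-2$. With work of Kupers--Randal-Williams \cite{KRW}, this determines it stably.

The calculation in \cite{MP2} rests on a finiteness theorem \cite{MP1} for $\HH_1$ with one particular infinite-dimensional coefficient system, the homology of the universal abelian cover of the surface. One would like a principle that controls a large class of such systems in all degrees.

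\subsection{Unitary coefficients}
For lattices there is such a principle. Following Bader--Sauer, a group $\Gamma$ has \emph{property $(T_k)$} if $\HH^j(\Gamma;V)=0$ for all $j\le k$ and all unitary representations $V$ without nonzero invariant vectors. Property $(T_1)$ is Kazhdan's property (T). Extending theorems of Borel \cite{Borel} and Garland \cite{Garland}, they proved that lattices in simple groups of rank $r$ over local fields of characteristic zero have $(T_{r-1})$ \cite{BS1}. Their survey \cite{BS2} notes that lattices are essentially the only known nontrivial examples.

\subsection{Main theorems}

\begin{maintheorem}\label{A}
For all $k,p,b\ge0$, the group $\Mod_{g,p}^b$ has property $(T_k)$ for all sufficiently large $g$. Thus for $j\le k$ and every unitary representation $V$,
\[\HH^j(\Mod_{g,p}^b;V)\cong \HH^j(\Mod_{g,p}^b;\C)\otimes V^{\Mod_{g,p}^b}.\]
\end{maintheorem}

This extends the stable calculation for the Torelli group to all of its finite-index subgroups.

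\begin{maintheorem}\label{B}
For every $k$ there is a $g_0$ such that for $g\ge g_0$ and every finite-index subgroup $N<\cI_g$, the map $\HH_j(N;\Q)\to\HH_j(\cI_g;\Q)$ is an isomorphism for $j\le k$.
\end{maintheorem}

Next let $\pi=\pi_1(\Sigma_g^1)$, based on the boundary, and let $K\lhd\pi$ be invariant under $\Mod_g^1$. The first (unreduced) $L^2$-cohomology of the corresponding cover is $\mathcal H_K=\HH^1(\pi;\ell^2(\pi/K))$. The cover studied in \cite{MP1} is $K=[\pi,\pi]$.

\begin{maintheorem}\label{C}
For every $k$ there is a $g_0$ such that for $g\ge g_0$, all $K$ as above, and $j\le k$,
\[\HH^j(\Mod_g^1;\mathcal H_K)\cong\begin{cases}0&\text{if $\pi/K$ is infinite},\\ \HH^j(\Mod_g^1;\HH^1(\pi;\C))&\text{if $\pi/K$ is finite}.\end{cases}\]
\end{maintheorem}

\begin{remark}
The proofs use compactness arguments and give no explicit bound on the genus.
\end{remark}

\subsection{Earlier work}
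For representations factoring through the action on homology modulo $\ell$, Theorem \ref{A} is due to Putman \cite{PutmanLevel}, with an explicit range. He also proved Theorem \ref{C} for the mod-$\ell$ homology covers.

In degree one, Theorem \ref{A} asserts property (T). We need this case to start an induction. It is listed as open in \cite{Nowak,PutmanLevel}, so we include a proof. In large genus it contradicts the announcement \cite{Andersen}.

\subsection{Crossing a subsurface}
Say that a vector is \emph{supported} on a subsurface $A$ if the mapping class group of the complement fixes it. The restriction of a cohomology class to $A$ takes values in vectors supported on $A$. In infinite genus, a vector that is supported on $A$ and can also be supported away from a system of arcs filling $A$ must be invariant. Since the space of filling systems is contractible, this suggests that the class vanishes.

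Two estimates from Hodge theory turn this into a proof. The first bounds the growth of $1$-cocycles as marked points are added. The second uses the Hodge index theorem to show that projections onto the invariants of large subsurfaces almost commute, uniformly over all unitary representations.

Several ideas are borrowed. Deducing vanishing from almost commuting projections goes back to Garland \cite{Garland} and Dymara--Januszkiewicz \cite{DJ}. The link between Lorentzian intersection forms and spectral gaps appears for matroids in \cite{ALOV}. Boggi used Hodge theory to study finite quotients of the curve complex; see \cite{PutmanCurve}. Harmonic maps to Hilbert space were applied to property (T) in \cite{KS}. The averaging in \S\ref{s:infinite} is modeled on the theory of tame representations of infinite symmetric and braid groups, as in \cite{GK}.

\subsection{Outline}
Part \ref{p:1} derives Theorems \ref{B} and \ref{C} from Theorem \ref{A}. Part \ref{p:2} develops the infinite-genus tools and treats degree one. Part \ref{p:3} treats higher degrees.

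\subsection{Notation and conventions}
Surfaces are connected, and $\Mod(S)$ consists of compactly supported mapping classes. It is generated by nonseparating Dehn twists in genus at least $2$ and is perfect in genus at least $3$. For these facts and the change of coordinates principle, see \cite{FM}.

For a subsurface $X\subset S$, let $G_X$ be the image of $\Mod(X)$. Deleting discs from $X$ does not change $G_X$. In a unitary representation, $P_X$ is the orthogonal projection onto the $G_X$-invariant vectors. We write $S\setminus\alpha$ for $S$ cut along $\alpha$. Ultraproducts are taken along a fixed nonprincipal ultrafilter.

Reduced cohomology means cocycles modulo the closure of the coboundaries. For a group $\Gamma$ with a fixed finite generating set, the norm of a $1$-cocycle $u$ is its maximum on the generators. Its \emph{reduced norm} $|u|_\Gamma$ is its distance to the coboundaries.

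We often use the following fact.
\begin{itemize}
\item[$(\clubsuit)$] Let $Z,\Lambda<\Gamma$ commute, with $\Lambda$ of type $F_\infty$. Acting on coefficients, $Z$ fixes every class restricted from $\Gamma$ to $\Lambda$. Hence projecting the coefficients to $V^Z$ does not change such a class in reduced cohomology.
\end{itemize}
The last sentence holds because the projection of a cocycle lies in the closed convex hull of its $Z$-orbit.

\part{Applications to covers and to the Torelli group}\label{p:1}

In this part we assume Theorem \ref{A}. We prove Theorem \ref{C} in \S\ref{s:covers} and Theorem \ref{B} in \S\ref{s:torelli}.

\section{Punctures, boundary components, and covers}\label{s:covers}

\subsection{Removing decorations}
The following lemma does not depend on Theorem \ref{A}, and reduces it to the case $p=0$, $b\ge1$.

\begin{lemma}\label{l:decorations}
Let $U$ be a complex representation of $\Mod_{g,p}^b$ with $g\ge2$, and let $n=\max(1,p+b)$. If $\HH^j(\Mod_g^{n};U)=0$ for $j\le k$, then $\HH^j(\Mod_{g,p}^b;U)=0$ for $j\le k$.
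\end{lemma}
\begin{proof}
Replacing a puncture by a boundary circle gives a central extension $\widetilde\Gamma\to\Gamma$ by $\Z$. The Gysin sequence $\HH^{j-2}(\Gamma;U)\to\HH^j(\Gamma;U)\to\HH^j(\widetilde\Gamma;U)$ and induction on $j$ handle the case $p+b\ge1$. Finally, $\HH^j(\Mod_g;U)\to\HH^j(\Mod_{g,1};U)$ is injective: multiplying a pullback by the vertical Euler class and integrating over the fiber multiplies the original class by $2-2g$.
\end{proof}

\subsection{Covers}
\begin{proof}[Proof of Theorem \ref{C}, assuming Theorem \ref{A}]
The group $\Mod_{g,1}^1=\pi\rtimes\Mod_g^1$ acts unitarily on $\ell^2(\pi/K)$. The $\pi$-invariant vectors are the constants if $\pi/K$ is finite, and are zero otherwise. Let $V$ be their orthogonal complement. Since $\pi$ is free and $V^\pi=0$,
\[\HH^j(\Mod_g^1;\HH^1(\pi;V))=\HH^{j+1}(\Mod_{g,1}^1;V).\]
This vanishes by Theorem \ref{A}.
\end{proof}

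\section{Finite-index subgroups of the Torelli group}\label{s:torelli}

\subsection{Tethered chains}\label{s:chains}
Let $S$ be compact of genus $g$, and let $J\subset\partial S$ be an interval. A \emph{tethered chain} is a pair of curves meeting once, together with an arc from one of them to $J$. Disjoint tethered chains form the simplices of a $\frac{g-3}2$-connected complex \cite{HV}. The vertices of a simplex are ordered along $J$, and $\Mod(S)$ is transitive on the simplices of each dimension.

For a simplex $\tau$, let $\Theta_\tau$ be a regular neighborhood of its chains, its tethers, and the subinterval of $J$ that they span. The stabilizer of $\tau$ is the mapping class group $G_\tau$ of $S_\tau=S\setminus\Theta_\tau$. This surface has genus $g-|\tau|$ and as many boundary circles as $S$. For $g\gg k$, the spectral sequence
\begin{equation}\label{e:ss}
E_1^{p,q}=\HH^q(G_\tau;U),\qquad \dim\tau=p\ge0,
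\end{equation}
converges to $\HH^{p+q}(\Mod(S);U)$ in degrees at most $k$.

\subsection{Symplectic coefficients}
Let $H=\HH^1(\Sigma_g;\C)$, and let $H_\lambda$ be the irreducible algebraic representation of $\Sp_{2g}$ given by a partition $\lambda$.

\begin{lemma}\label{l:symplectic}
Fix $k$ and $w$. The following holds for all large $g$. Let $V$ be a finite-dimensional representation of $\Mod_g^1$ with finite image, and let $\lambda_1\le w$. If $V$ has no invariants, or if $\lambda$ has more than $3k$ rows, then $\HH^j(\Mod_g^1;V\otimes H_\lambda)=0$ for $j\le k$.
\end{lemma}
\begin{proof}
\step{1}{The lemma holds if the bound on $g$ may depend on $\lambda$.}
For trivial $V$, stable cohomology vanishes when $|\lambda|>3j$ \cite{Kawazumi,KRW}. So suppose that $V$ has no invariants, and put $r=|\lambda|$. The $r$-fold fiber power of the universal $\Sigma_g^1$-bundle is stratified by its diagonals. The strata are classifying spaces of groups $\Mod_{g,s}^1$ with $s\le r$, and their normal bundles are oriented. By Theorem \ref{A} and the Gysin sequences, the fiber power has no $V$-cohomology in degrees at most $k+r$. The bundle has a section, so $\HH^j(\Mod_g^1;V\otimes H^{\otimes r})$ is a summand of this cohomology in degree $j+r$.

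\step{2}{Only finitely many $\lambda$ need to be considered.}
We induct on $k$, the case $k=0$ being clear. Choose $m$ so large that, from genus $m-k-1$ on, we have \eqref{e:ss}, the inductive hypothesis, and Step 1 for partitions with at most $5k+2$ rows.

Restricting from $\Sp_{2g}$ to $\Sp_{2g-2}$ lengthens no row and removes at most two rows. Suppose $\lambda$ has more than $5k+2$ rows. Then $E_1^{p,q}=0$ for $p\le k$ and $q<k$, so restriction to genus $g-1$ is injective on $\HH^k$. In genus $g-1$, the constituents with at most $5k+2$ rows still have more than $3k$ rows, so they carry no $\HH^k$. We can therefore repeat the argument, and restriction to genus $m$ is injective.

The restricted class is fixed by the complementary group $\Mod_{g-m}^1$. A finite-index subgroup of that group acts trivially on $V$ and has Zariski dense image in $\Sp_{2g-2m}$. So if the class is nonzero, $H_\lambda$ has an $\Sp_{2g-2m}$-invariant vector. This forces $\lambda$ to have at most $2m$ rows.
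\end{proof}

\subsection{Finite dimensionality}
The next proof is Gaifullin's argument \cite{Gaifullin} for $N=\cI_g$, with a twist replaced by one of its powers.

\begin{lemma}\label{l:findim}
Let $g\ge3$, let $N\lhd\Mod_g$ have finite index in $\cI_g$, and let $j\le g-2$. Then $\HH_j(N;\C)$ is finite-dimensional. Moreover, there is an $m\ge1$ such that $(T^m-1)^{j+1}$ annihilates it for every nonseparating twist $T$.
\end{lemma}
\begin{proof}
Put $E=\Mod_g/N$. Choose $m$ so that $T_c^m$ centralizes the finite group $\cI_g/N$. The Torelli group is transitive on the curves $c'$ homologous to $c$, so all the $T_{c'}^m$ have the same image $t\in E$.

The complex of curves homologous to $c$ is $(g-3)$-acyclic \cite{Minahan}, so its $N$-equivariant homology surjects onto $\HH_j(N;\C)$. The first page of the equivariant spectral sequence is a sum of homology groups of stabilizers $N_\sigma$. On such a summand $t$ acts as $T_{c'}^m$ with $c'\in\sigma$, which centralizes $N_\sigma$. Hence $(t-1)^{j+1}$ annihilates $\HH_j(N;\C)$.

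Suppose inductively that the homology of $N$ is finite-dimensional below degree $j$. These lower groups are then of type $FP_\infty$ over $\C[E]$. The homology of $N$ is computed by finitely generated free $\C[E]$-modules, so $\HH_j(N;\C)$ is finitely generated over $\C[E]$. By Tavgen's theorem \cite{Tavgen}, $\Sp_{2g}(\Z)$ is a product of finitely many cyclic groups generated by transvections. Each corresponding twist satisfies a polynomial on $\HH_j(N;\C)$, so every vector has an orbit with finite-dimensional span.
\end{proof}

\subsection{The proof}
\begin{proof}[Proof of Theorem \ref{B}, assuming Theorem \ref{A}]
By transfer we may shrink $N$. Since $\cI_g$ is finitely generated \cite{Johnson}, we may assume that $N\lhd\Mod_g$.

By Lemma \ref{l:findim}, the image of $\Mod_g$ acting on $\bigoplus_{j\le k}\HH^j(N;\C)$ is a finitely generated linear group, and so is residually finite. The image of $\cI_g$ is finite. There is therefore a finite-index normal subgroup $\Gamma\supset N$ of $\Mod_g$ such that $\Gamma\cap\cI_g$ acts trivially. By transfer, $N$ and $\Gamma\cap\cI_g$ have the same cohomology in these degrees. We may thus assume that $N=\Gamma\cap\cI_g$.

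Let $V$ be the complement of the $\cI_g$-invariants in $\C[\Mod_g/\Gamma]$. We must show that $\HH^j(\cI_g;V)=0$ for $j\le k$. Otherwise let $M=\HH^j(\cI_g;V)$ be the first nonzero group. It is finite-dimensional, so
\[\HH^j(\Mod_g;V\otimes M^*)=(M\otimes M^*)^{\Sp_{2g}(\Z)}\ne0.\]
By superrigidity \cite[\S16]{BMS}, $M^*$ is a sum of terms $V'\otimes H_\lambda$, where $V'$ is a representation of $\Sp_{2g}(\Z)$ with finite image. A transvection has a Jordan block of size $\lambda_1+1$ on $H_\lambda$, so Lemma \ref{l:findim} gives $\lambda_1\le k$. Also $V\otimes V'$ has no invariants, since it has no $\cI_g$-invariants. This contradicts Lemmas \ref{l:symplectic} and \ref{l:decorations}.
\end{proof}

\part{Infinite genus and degree one}\label{p:2}

Fix $b\ge1$. Let $\Sigma_\infty$ be the one-ended surface of infinite genus with $b$ boundary circles, and put $G=\Mod(\Sigma_\infty)$. Exhaust $\Sigma_\infty$ by subsurfaces $S_m\cong\Sigma_m^{b+1}$ containing $\partial\Sigma_\infty$. The remaining boundary circle of $S_m$ is its \emph{outer} boundary. Capping it gives a surjection $\Mod(S_g)\to\Mod_g^b$.

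The results of \S\ref{s:infinite} and \S\ref{s:filling} are used in every degree. In \S\ref{s:growth} we bound the growth of cocycles, and in \S\ref{s:T} we prove property (T).

\section{Invariant vectors in infinite genus}\label{s:infinite}

Fix a unitary representation of $G$. Call a subsurface \emph{large} if it contains a neighborhood of the end.

\subsection{Cutting along one arc}

\begin{lemma}\label{l:onearc}
Let $X$ be large. Let $\alpha\subset X$ be an arc with endpoints on $\partial\Sigma_\infty$ that does not separate $X$. Then $P_XP_{\Sigma_\infty\setminus\alpha}=P_{\Sigma_\infty}$.
\end{lemma}
\begin{proof}
Let $w$ be fixed by $G_{\Sigma_\infty\setminus\alpha}$. We must show that $P_Xw$ is $G$-invariant.

Let $I_0,I_1$ be small boundary intervals around the ends of $\alpha$, oriented so that parallel copies of $\alpha$ meet them in the same order. Every nonseparating arc $\beta$ from $I_0$ to $I_1$ has the form $f(\alpha)$, and $w_\beta=fw$ is well defined. Write $\beta<\beta'$ if the two arcs are disjoint, their union is nonseparating, and $\beta$ comes first in both intervals. Such pairs form a single orbit, so $t=\re\ip{w_\beta,w_{\beta'}}$ is a constant.

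For a family $\sigma$ of $m$ pairwise comparable arcs, let $z_\sigma$ be the average of the $w_\beta$. If each arc of $\sigma$ is comparable to each arc of another such family $\sigma'$, then
\begin{equation}\label{e:close}
\|z_\sigma-z_{\sigma'}\|^2=2(\|w\|^2-t)/m\le4\|w\|^2/m.
\end{equation}

Fix nonseparating curves $d_1,\dots,d_s$. Choose a neighborhood $O\subset X$ of the end that is bounded by one circle and misses these curves. A \emph{route} is a pair of disjoint arcs from $I_0$ and $I_1$ to $\partial O$. Two routes are \emph{adjacent} if they are disjoint and the same one comes first in both intervals.

Any two routes $\xi,\xi'$ are joined by a sequence of adjacent routes. Indeed, if they meet, take the intersection point nearest to $\partial O$ on an arc of $\xi'$. Divert the arc of $\xi$ through this point so that it follows $\xi'$ to $\partial O$, and push the result off $\xi$. Replace the other arc of $\xi$ by a parallel copy on the matching side. This gives an adjacent route with fewer intersections. Once the routes are disjoint, exchange their arcs one at a time in the same way.

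Choose a route $\xi_0\subset X$ and routes $\xi_i$ missing $d_i$, and join $\xi_0$ to each $\xi_i$. For each route $\xi$ that occurs, take $m$ parallel copies. Close up all these copies by disjoint arcs in $O$ with connected complement, which is possible because $O$ has infinite genus. We obtain families $\sigma(\xi)$, and \eqref{e:close} applies to adjacent routes.

Put $z=z_{\sigma(\xi_0)}$. It is an average of $G_X$-translates of $w$, so $P_Xz=P_Xw$. Since $T_{d_i}$ fixes $z_{\sigma(\xi_i)}$, we have $\|T_{d_i}z-z\|=O(m^{-1/2})$. Take weak limits, first in $m$ and then over finite sets of curves. This yields a $G$-invariant vector $z_\infty$ with $P_Xw=P_Xz_\infty=z_\infty$.
\end{proof}

\subsection{Commuting projections}

\begin{proposition}\label{p:commute}
Let $X$ and $Y$ be large subsurfaces in general position with $X\cap Y$ connected. Then $P_XP_Y=P_{X\cup Y}$. In particular, $P_X$ and $P_Y$ commute.
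\end{proposition}
\begin{proof}
After deleting discs from $X\setminus Y$, the surface $X$ is obtained from $X\cap Y$ by attaching bands. Let $\alpha_1,\dots,\alpha_q$ be their cocores. Cut $X$ and $X\cup Y$ along $\alpha_{i+1},\dots,\alpha_q$ to obtain $X_i$ and $Y_i$. Lemma \ref{l:onearc}, applied in the surface $Y_{i+1}$, gives
\[P_XP_{Y_i}=P_XP_{X_{i+1}}P_{Y_i}=P_XP_{Y_{i+1}}.\]
Since $P_{Y_0}=P_Y$ and $Y_q=X\cup Y$, the result follows.
\end{proof}

\section{Filling systems}\label{s:filling}

Let $A=S_m$ with $m\ge2$, and let $A^c$ be the closure of its complement. Suppose we are given finitely many disjoint pairs of points on the outer boundary of $A$, called \emph{ports}. A \emph{filling system} is a set of disjoint arcs in $A$, each joining the two points of a port, that cuts $A$ into discs and collars of the components of $\partial\Sigma_\infty$. Up to isotopy fixing $\partial A$, the filling systems form a $G_A$-poset $\cF$ under inclusion.

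\begin{lemma}\label{l:filling}
The ports can be chosen so that some contractible $G_A$-space maps equivariantly to $|\cF|$.
\end{lemma}
\begin{proof}
Collapse the outer boundary to a point and regard the other boundary circles as punctures. Harer \cite[\S\S1--2]{HarerVCD} proved that the space of projectively weighted filling arc systems based at this point is contractible. It retracts equivariantly onto a spine, the order complex of the filling arc systems.

Identify the outer boundary with $\R/\Z$. Realize a point of the spine by bands, with widths proportional to the weights, whose ends tile $\R/\Z$. Up to isotopy fixing $\partial A$, these realizations form a principal $\R$-bundle $\mathcal T$ over the spine, where $\R$ rotates the ends. So $\mathcal T$ is contractible. By the definition of the spine, there is an $\epsilon>0$ such that the bands of width at least $\epsilon$ always fill.

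Take an integer $L>10/\epsilon$. For each pair $\{l,l'\}$ of distinct points of $\frac1L\Z/\Z$, make a port by slightly perturbing $l$ and $l'$. Do this so that pairs sharing a point become unlinked.

The leaves of a band join $t$ to $\mu-t$ for some constant $\mu$. Call $\{l,l'\}$ \emph{active} in the band if $l$ and $l'$ lie in the interiors of its two opposite ends and $|l+l'-\mu|<1/L$. In that case join the port by an arc in the band. Two ports active in one band are unlinked, since otherwise their sums $l+l'$ would differ by at least $2/L$. So the arcs are disjoint. Every band of width at least $\epsilon$ contains one, so they fill.

Weight each arc by the least margin by which its defining inequalities hold. These weights are continuous and equivariant on $\mathcal T$. As $s>0$ varies, the sets of arcs of weight at least $s$ form a chain. Keep the members that fill, and give each a barycentric coordinate proportional to the length of its interval of values of $s$. This defines the map $\mathcal T\to|\cF|$.
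\end{proof}

We always use such a set of ports.

\section{Growth of cocycles}\label{s:growth}

\subsection{Statement}
Fix a closed Riemannian surface $F$ of genus $g\ge6$ and an embedded arc $I\subset F$. Fix also a finite symmetric generating set for the group $\Mod_g^1$ of the complement of a disc around $I$. Mark $s\ge1$ points of $I$ at mutual distance at least $\delta$, where $\delta\le1$.

Call $f\in\Mod_{g,s}$ \emph{$C$-controlled} if it is a product of at most $C$ factors, each of which is either
\begin{itemize}
\item one of the fixed generators, or
\item a pure braid in which each point travels distance at most $C$ and the points stay $\delta/C$ apart.
\end{itemize}
The Hodge class $\lambda$ and the cotangent classes $\psi_l$ form a basis of $\HH^2(\Mod_{g,s};\R)$. With the boundary classes they form a basis of $\HH^2(\overline\cM_{g,s};\R)$ \cite{AC}. Cup products of cocycles are taken using the inner product on the coefficients.

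\begin{proposition}\label{p:growth}
Let $u$ be a $1$-cocycle of $\Mod_{g,s}$ in a unitary representation $V$. There are cocycles $u',u''$, with $u'$ equal to $u$ in reduced cohomology, such that the following holds. Write
\[\re[u''\cup u']=a\lambda+\textstyle\sum_lc_l\psi_l,\qquad K=\max(|a|,|c_1|,\dots,|c_s|).\]
Then $\|u'(f)\|,\|u''(f)\|\le C's^2\delta^{-1}\sqrt K$ for every $C$-controlled $f$. The constant $C'$ depends only on $C$ and the fixed data, and not on $s$, $\delta$ or $V$.
\end{proposition}

\subsection{Proof}
\begin{proof}
\step{1}{Let $T=\int e^{i\theta}\,dE(\theta)$ be a Dehn twist, where $-\pi<\theta\le\pi$. Then $E(\{0\})u(T)=0$ and $\int|\theta|^{-1}\,d\|E(\theta)u(T)\|^2<\infty$.}
This is a form of the Heisenberg inequality used in \cite{Ozawa}. The twist $T$ is a product of commutators in its centralizer $Z$, because some complementary piece of its curve has genus at least $3$. For $x\in Z$ we have $(x-1)u(T)=(T-1)u(x)$. So $E(\{0\})u(T)$ is $Z$-invariant. It is the value at $T$ of the homomorphism $Z\to V^Z$ obtained by projecting $u$, and hence is zero.

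For a compact interval $J\subset(0,\pi/2]$, put $y=(T-1)^{-1}E(J)u(T)$. Then $(x-1)y=E(J)u(x)$ for $x\in Z$. The function $\phi(x)=\im\ip{xy,y}$ satisfies $\phi(x^{-1})=-\phi(x)$ and
\[\phi(xx')-\phi(x)-\phi(x')=\im\ip{(x'-1)y,(x^{-1}-1)y}.\]
It follows that $\phi(T)$ is bounded independently of $J$. Now $\phi(T)=\int_J\sin\theta\,|e^{i\theta}-1|^{-2}\,d\|E(\theta)u(T)\|^2$. Negative $\theta$ is treated in the same way.

\step{2}{We construct $u'$ and $u''$.}
Give the orbifold $\cM_{g,s}$ a complete K\"ahler metric of Poincar\'e type. The cocycle $u$ defines a flat bundle of affine Hilbert spaces over it. We first construct a section of finite energy.

Near a boundary point, write the nodal parameters as $\exp 2\pi i(x_l+it_l)$. The metric in these directions is comparable to $\sum(dx_l^2+dt_l^2)/t_l^2$. Let $T_l=e^{i\theta_l}$ be the corresponding commuting twists. Partition their joint spectrum, with the origin removed, into sets on which $|\theta_j|$ is the largest of the $|\theta_l|$. Let $E_j$ be the spectral projections of these sets, and put
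\[\Phi(x,t)=\sum_j\frac{\exp\left(\sum_l(i\theta_lx_l-|\theta_l|t_l)\right)-1}{e^{i\theta_j}-1}\,E_ju(T_j).\]
This is equivariant, by Step 1 and the identities $(T_l-1)u(T_j)=(T_j-1)u(T_l)$. Both
\[\int_1^\infty\min(1,\theta^2t^2)\,t^{-2}dt\quad\text{and}\quad\int_1^\infty\theta^2e^{-2|\theta|t}\,dt\]
are $O(|\theta|)$. So by Step 1, $\Phi$ and $d\Phi$ are square integrable on a fundamental domain. Average over the finite orbifold group, and patch with a smooth partition of unity on $\overline\cM_{g,s}$. Its gradients are bounded, so the resulting section has finite energy.

Project the derivative of this section orthogonally to the closure of $dC_c^\infty$. We get an $L^2$ harmonic form $h$ representing the reduced class of $u$. On a complete K\"ahler manifold, the type components of an $L^2$ harmonic form are closed \cite{Gromov}. The proof uses only the K\"ahler identities and cutoff functions, so it applies to flat Hilbert bundles over orbifolds. Thus $h'(\xi)=h(i\xi)$ is also closed.

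Let $u'$ and $u''$ be the period cocycles of $h$ and $h'$, at a basepoint chosen in Step 4. The form $\Omega=\re\ip{h'\wedge h}$ is a closed $(1,1)$-form representing $\re[u''\cup u']$, and
\[|\xi|^2:=\Omega(\xi,i\xi)=\|h(\xi)\|^2+\|h'(\xi)\|^2.\]
It remains to bound lengths of loops in this seminorm.

\step{3}{Moving the marked points.}
The form $\Omega$ has finite mass. By the Skoda--El Mir theorem, its extension by zero to $\overline\cM_{g,s}$ is a closed positive current. Here and below one may work on a smooth projective Galois cover \cite{BP}. Let $L$ be the class of this current. The current has no mass on any divisor, so $L$ restricts to a pseudoeffective class on every prime divisor \cite[Proposition 2.4]{Boucksom}.

For a set $J$ of at least two marked points, let $\Delta_J$ be the divisor where exactly these points lie on a rational tail. Let $-e_J$ be its coefficient in $L$, and put $e_{\{l\}}=c_l$. For any nonempty $J$, let $B_J$ be the curve obtained by moving that tail, or that single point, over a fixed Riemann surface. The standard intersection numbers give
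\[L\cdot B_J=(2g-2+s-|J|)\,e_J+\sum_{l\notin J}(c_l-e_{J\cup\{l\}}).\]
For $|J|\ge2$ these curves cover $\Delta_J$, so $L\cdot B_J\ge0$. Descending induction on $|J|$ gives $e_J\ge-(s-|J|)K$. Therefore
\[\int_{B_{\{l\}}}\Omega\le L\cdot B_{\{l\}}=O(s^2K).\]

Suppose the underlying Riemann surface stays in a fixed compact set and the points stay $\delta/C$ apart. The restriction of $h$ to $B_{\{l\}}$ is harmonic. By the mean value inequality on a disc of radius comparable to $\delta$, moving one point at unit speed has seminorm $O(s\delta^{-1}\sqrt K)$. So moving all the points at bounded speed has seminorm $O(\Lambda)$, where $\Lambda=s^2\delta^{-1}\sqrt K$.

\step{4}{Moving the Riemann surface.}
In the Satake compactification of $\cM_g$, the boundary and the locus of curves with automorphisms have codimension at least $2$. A general linear section is thus a complete smooth curve $B$ avoiding both, and $\pi_1(B)\to\Mod_g$ is onto by the Lefschetz theorem. Let $Y\to B$ be the bundle of unit tangent vectors to the fibers of the universal curve. It is a closed $5$-manifold, and $\pi_1(Y)\to\Mod_g^1$ is onto.

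There is a closed $3$-form $\nu$ on $Y$ that is a volume form on each fiber. Indeed, the obstruction to extending the fiber class lies in $\HH^2(B;\HH^1(\Sigma_g;\R))=0$. A representative of an extension can then be corrected by an exact form, using a partition of unity on $B$.

Define $\iota\colon Y\to\cM_{g,s}$ by placing the marked points on the geodesic segment of a fixed small length in the given direction, spaced as they are on $I$. The tangent lines at these points are trivialized, so $\iota^*\psi_l=0$. Hence $\int_Y\iota^*\Omega\wedge\nu=O(K)$.

Let $v_1,v_2$ be horizontal lifts of $\xi,i\xi$, where $\xi$ is a unit vector on $B$. The vector $\iota_*v_2-i\,\iota_*v_1$ only moves the marked points, and does so at bounded speed. The same is true of the images of unit vectors tangent to the fibers of $Y$. Step 3 gives
\[\iota^*\Omega\wedge\nu\ge\left(c\,|\iota_*v_1|^2-O(\Lambda|\iota_*v_1|+\Lambda^2)\right)d\mathrm{vol}\]
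with $c>0$ fixed. Integrating, we see that $\iota^*h$ and $\iota^*h'$ have $L^2$ norm $O(\Lambda)$.

By Fubini's theorem, a fixed small ball in $Y$ contains a point $y$ at which the fixed generators are represented by loops of length $O(\Lambda)$. Take $\iota(y)$ as the basepoint. Over this ball the fibers are identified with $(F,I)$ by uniformly bi-Lipschitz maps, so Step 3 bounds the controlled braids as well.
\end{proof}

\subsection{Detecting the cup product}
Let $\Gamma_l\cong\Mod_{5,1}^1$ be the group of a genus $5$ subsurface with one boundary circle that contains only the $l$th marked point. On $\Gamma_l$ the classes $\lambda$ and $\psi_l$ are independent \cite{HarerH2}, and the other $\psi$ classes vanish. Evaluating the cup product on two fixed $2$-cycles gives
\begin{equation}\label{e:detect}
|a|+|c_l|\le C_0\,|u|_{\Gamma_l}\,|u''|_{\Gamma_l}
\end{equation}
for an absolute constant $C_0$. If $K=0$ then $u'=0$, because every mapping class is $C$-controlled for some $C$. Thus a nonzero reduced class has nonzero restriction to some $\Gamma_l$.

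\section{Property (T)}\label{s:T}

\begin{theorem}\label{t:T}
For each $b\ge1$, the group $\Mod_g^b$ has property \textup{(T)} for all large $g$.
\end{theorem}

\subsection{Averaging over twists}
Take $A=S_6$. Join the two points of each port $p$ by an arc $\beta_p\subset A^c$, with these arcs disjoint. Choose $S_M$ containing them, and cap all its boundary circles to get a closed surface $F$. Let $I\subset F$ be an embedded arc that passes through the centers of the $b$ caps of $\partial\Sigma_\infty$ and crosses each $\beta_p$. For each $p$, fix a short segment of $I$ across $\beta_p$.

For $r\ge1$, mark the $b$ centers and $r+1$ equally spaced points on each segment. Remove small discs around the marked points to get $F_r\supset A$. We can embed $F_r$ in $\Sigma_\infty$, by the identity on $A$, so that its complement $R_r$ is connected.

An arc $\alpha$ with port $p$ closes up to a curve $\alpha\cup\beta_p$. Let $T_{\alpha,1},\dots,T_{\alpha,r}$ be the twists about parallel copies of this curve that pass through the $r$ gaps between the marked points. For $\rho\in\cF$, the twists $T_{\alpha,j}$ with $\alpha\in\rho$ commute. Put
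\[M_\rho=\prod_{\alpha\in\rho}\prod_{j=1}^r\frac{1+T_{\alpha,j}}2.\]
We have $fM_\rho f^{-1}=M_{f\rho}$ for $f\in G_A$.

\begin{lemma}\label{l:mixing}
In a unitary representation of $G$ without invariants, $\|P_{A^c}M_\rho\|^2\le|\rho|\,2^{-r}$.
\end{lemma}
\begin{proof}
Let $v$ be fixed by $G_{A^c}$. Then $\|M_\rho^*v\|^2$ is the average of $\ip{T^nv,v}$. Here $T^n=\prod T_{\alpha,j}^{n_{\alpha,j}}$, and $n$ is the difference of two independent uniform $\{0,1\}$-vectors. Outside an event of probability at most $|\rho|2^{-r}$, each $\alpha$ has an index $j$ with $n_{\alpha,j}=\pm1$. We show that then $\ip{T^nv,v}=0$.

For each $\alpha$, attach to $R_r$ a band across that $j$th gap. This gives a large subsurface $Y\subset A^c$, so $G_{T^nY}$ fixes $T^nv$. The surface $T^nY$ meets $A$ in one strip along each arc of $\rho$. Hence $A^c\cap T^nY$ is connected, and the complement of $A^c\cup T^nY$ consists of discs and boundary collars. Proposition \ref{p:commute} gives $P_{A^c}P_{T^nY}=0$.
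\end{proof}

\subsection{The proof}
\begin{proof}[Proof of Theorem \ref{t:T}]
Suppose that $\Mod_{g_n}^b$ does not have property (T), where $g_n\to\infty$. By Shalom's theorem \cite{Shalom}, it has a cocycle $u_n$ in a unitary representation $V_n$ that is nonzero in reduced cohomology.

In genus at least $3$, a reduced class descends to the group in which boundary circles are replaced by punctures. Indeed, by $(\clubsuit)$ we may project to the invariants of the boundary twists. The projected cocycle takes invariant values on these central twists, and so vanishes on them because the group is perfect. By the discussion after \eqref{e:detect}, it follows that $|u_n|_{G_A}\ne0$, where $u_n$ is viewed as a cocycle of $\Mod(S_{g_n})$. Normalize so that $|u_n|_{G_A}=1$.

By Lemma \ref{l:filling}, there is a $\rho\in\cF$ that is joined by a path to $f\rho$ for each generator $f$ of $G_A$. Fix these paths. Now fix $r$ and let $n$ be large. Implied constants below are independent of $r$ and $n$.

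\step{1}{A polynomial bound.}
Apply Proposition \ref{p:growth} to the restriction of $u_n$ to $F_r$, with $s$ and $\delta^{-1}$ both $O(r)$. The following elements are $C$-controlled for a fixed $C$.
\begin{itemize}
\item The generators of $G_A$. More generally, take a fixed diffeomorphism of $F$ that is the identity near the caps and the segments. It differs from a fixed element of $\Mod(F\setminus I)$ by the braid traced out by a fixed isotopy.
\item The twists $T_{\alpha,j}$, for the arcs $\alpha$ in our paths. Each is such a fixed diffeomorphism, followed by a push of $j$ points around parallel circles in an annulus.
\item Generators of suitable groups $\Gamma_l$. Use a fixed genus $5$ subsurface missing $I$, and pushes of the $l$th point that leave $I$ transversely.
\end{itemize}
Since $R_r$ is connected, the subsurface of $\Sigma_\infty$ defining $\Gamma_l$ can be moved to one of finitely many subsurfaces of $A$. So $|u_n|_{\Gamma_l}=O(1)$. Then \eqref{e:detect} gives $K=O(r^3\sqrt K)$. Hence $u_n'$ has size $O(r^6)$ on all the listed elements.

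\step{2}{An exponential bound.}
Use the affine action defined by $u_n'$, and put $x_\sigma=M_\sigma\cdot0$. For systems $\sigma\subset\sigma'$ in our paths, $x_{\sigma'}-x_\sigma$ is the image under the linear operator $M_\sigma$ of a vector of norm $O(r^7)$. Also $f\cdot x_\rho-x_{f\rho}=M_{f\rho}u_n'(f)$. So for each generator $f$ of $G_A$, the vector
\[v_n(f)=f\cdot x_\rho-x_\rho\]
is a sum of boundedly many terms $M_\sigma y$ with $\|y\|=O(r^7)$.

The cocycle $v_n$ represents the reduced class of $u_n$ on $G_A$. By $(\clubsuit)$, so does its projection to the invariants of $G_{S_{g_n}\setminus A}$. This projection therefore has norm at least $1$.

The ultraproduct $V$ of the $V_n$ is a unitary representation of $G$. The $v_n$ define a cocycle $v$ of $G_A$ in $V$ with $\|P_{A^c}v\|\ge1$. Its component in $V^G$ is a homomorphism, and is zero because $G_A$ is perfect. Lemma \ref{l:mixing} now gives $1=O(r^72^{-r/2})$. This is false for large $r$.
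\end{proof}

\part{Higher degrees}\label{p:3}

In \S\ref{s:angles} we prove an approximate form of Proposition \ref{p:commute} in finite genus. In \S\ref{s:complexes} we use it to show that two complexes of invariant vectors are exact. The induction proving Theorem \ref{A} is carried out in \S\ref{s:final}.

\section{Invariant vectors in finite genus}\label{s:angles}

\subsection{The Hodge index theorem}

\begin{lemma}\label{l:index}
Let $U$ be a dense Zariski open subset of a smooth projective surface. Let $\cV$ be a flat Hilbert bundle on $U$ without nonzero parallel sections. For $i=1,2$, let $D_i$ be a $\Q$-divisor, and let $x_i$ be a parallel section of $\cV$ over the part of $U$ near the support of $D_i$. Suppose each function $\ip{x_i,x_j}$ is constant where defined. Then
\[\textstyle\sum_{i,j}\ip{x_i,x_j}\,D_i\cdot D_j\le0.\]
\end{lemma}
\begin{proof}
Represent $D_i$ by a smooth closed real $(1,1)$-form $\eta_i$ supported near it, and put $\eta=x_1\eta_1+x_2\eta_2$. The sum in question is $\int\ip{\eta\wedge\eta}$.

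Give $U$ a complete K\"ahler metric of finite volume that dominates a smooth metric on the surface. The trace of $\eta$ is then in $L^2$. By completeness, $L^2$ harmonic sections of $\cV$ are parallel, and hence zero. So the Laplacian maps $C_c^\infty(\cV)$ onto a dense subspace of $L^2$. We can therefore choose $\phi\in C_c^\infty(\cV)$ such that $\eta'=\eta-i\partial\bar\partial\phi$ has trace of arbitrarily small $L^2$ norm.

By Stokes' theorem, $\int\ip{\eta'\wedge\eta'}=\int\ip{\eta\wedge\eta}$. Pointwise, the trace-free part of $\eta'$ contributes nonpositively to $\ip{\eta'\wedge\eta'}$. The lemma follows.
\end{proof}

\subsection{Nested subsurfaces}
View $S_m$ as a subsurface of $\Sigma_g^b$ for $m\le g$.

\begin{proposition}\label{p:nested}
There is a constant $C=C(b)$ with the following property. Let $1\le m<m'\le g$, and let $V$ be a unitary representation of $\Mod_g^b$ without invariants. If $w$ is fixed by the group of the complement of $S_m$, then $\|P_{S_{m'}}w\|\le C\sqrt{m/m'}\,\|w\|$.
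\end{proposition}
\begin{proof}
Put $x=P_{S_m}w$ and $x'=P_{S_{m'}}w$. These vectors are fixed by the full stabilizers of $S_m$ and $S_{m'}$, and $\ip{x,x'}=\|x'\|^2$. Both are fixed by the boundary twists, so we may assume that $V$ is a representation of $\Mod_{g,b}$. Set
\[d=b+3,\qquad N=2g+2d-2,\qquad i=2m+d-1,\qquad j=2m'+d-1.\]
Let $U_0$ be the space of squarefree monic polynomials of degree $N$ with constant term $1$. For each of them, consider the connected degree $d$ covers of $\mathbb P^1$ simply branched at exactly its roots, with the points above $0$ numbered. Mark the first $b$ of these points. We obtain a finite covering $\widetilde U_0\to U_0$ carrying a family of $b$-pointed curves of genus $g$.

\step{1}{The space $\widetilde U_0$ is connected, and its monodromy group is $\Mod_{g,b}$.}
The group $\pi_1(U_0)$ contains all braids supported in a disc that avoids $0$ and contains the roots. The sheets of $\widetilde U_0$ are the sequences of $N$ transpositions that generate the symmetric group on $d$ letters and have product $1$. By Clebsch's theorem, these braids act transitively on the sheets.

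Start with a simple triple cover. Attach $b$ further sheets to it, each by a nearby pair of branch points, and let these sheets carry the marked points. Every mapping class of the closed surface is the lift of a homeomorphism of the sphere under the triple cover \cite[Theorem 4]{Hilden}. We can isotope this homeomorphism so that it and its lift are the identity over a disc containing $0$ and the new pairs. So the monodromy surjects onto $\Mod_g$.

Each new sheet is a disc containing one marked point. Moving its pair of branch points pushes that point around any desired loop. These pushes generate the kernel of $\Mod_{g,b}\to\Mod_g$.

\step{2}{A toric surface.}
Fix generic values for all the coefficients except those of degrees $i$ and $j$, which we call $y$ and $z$. This gives an open subset $U\subset\C^2$. The projection from $U_0$ to the other coefficients is smooth and onto an affine space, with connected fibers. So $\pi_1(U)\to\pi_1(U_0)$ is onto \cite[Lemma 1.5]{Nori}. Let $\cV$ be the flat bundle on $U$ obtained by summing $V$ over the sheets, with the averaged inner product. By Step 1, it has no nonzero parallel sections.

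Compactify $\C^2$ torically by adding divisors $D_1$ and $D_2$ in the directions $(N-i,N-j)$ and $(i,j)$ of the $(\log|y|,\log|z|)$-plane. After rescaling them by positive rationals, the polar divisors of $y$ and $z$ are $(N-i)D_1+iD_2$ and $(N-j)D_1+jD_2$. The divisor $D_1$ misses the closure of $\{y=0\}$, and $D_2$ misses that of $\{z=0\}$. Hence
\begin{equation}\label{e:toric}
D_1^2=-\tfrac i{N-i}\,D_1\cdot D_2,\qquad D_2^2=-\tfrac{N-j}j\,D_1\cdot D_2,\qquad D_1\cdot D_2>0.
\end{equation}

Near $D_1$, both $|y|$ and $|y|^j/|z|^i$ are large. For a large constant $c$, the term of degree $i$ then dominates all the others on the circle of radius $(c/|y|)^{1/i}$. So this circle encloses exactly $i$ roots. Similarly, near $D_2$ the circle of radius $(|z|/c)^{1/(N-j)}$ encloses exactly $j$ roots.

\step{3}{The estimate.}
Near $D_1$, consider a sheet whose monodromy around the small circle is a $d$-cycle. The preimage of the enclosed disc has genus $m$, has one boundary circle, and contains all the marked points. It is thus a translate of $S_m$, and it determines a translate of $x$. Define $x_1$ to be this vector on such sheets and zero on the others. Define $x_2$ near $D_2$ in the same way, using $x'$.

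Then $\|x_1\|\le\|x\|$ and $\|x_2\|\le\|x'\|$. Also $\ip{x_1,x_2}=\kappa\|x'\|^2$, where $\kappa$ is the fraction of sheets on which both monodromies are $d$-cycles.

This fraction is bounded below in terms of $d$. Indeed, fix a $d$-cycle $\gamma$. Three consecutive blocks of $i$, $j-i$ and $N-j$ random transpositions have products $\gamma$, $1$ and $\gamma^{-1}$ with probability bounded below. This holds because each of the three probabilities is positive and tends to $2/d!$ as the block grows.

Apply Lemma \ref{l:index}, on a resolution of the toric surface, to all scalar multiples of $x_1$ and $x_2$. With \eqref{e:toric} it gives
\[\kappa\|x'\|^2\le\sqrt{\frac{i(N-j)}{j(N-i)}}\,\|x\|\,\|x'\|\le\sqrt{i/j}\,\|w\|\,\|x'\|.\qedhere\]
\end{proof}

\subsection{Almost commuting projections}

\begin{proposition}\label{p:angle}
Given $b$, $q$ and $\epsilon>0$, there is a $g_1$ with the following property. Let $S$ be compact with at most $b$ boundary circles, and let $X\subset S$ be a subsurface. Take $q$ disjoint arcs in $X$ with endpoints on $\partial S$, such that $X$ cut along them is connected of genus at least $g_1$. Let $Y$ be $S$ cut along them. Then $\|P_XP_Y-P_S\|\le\epsilon$ in every unitary representation of $\Mod(S)$.
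\end{proposition}
\begin{proof}
As in Proposition \ref{p:commute}, it is enough to treat one arc $\alpha$. Suppose the statement fails for a sequence $(S^{(n)},X_n,\alpha_n)$, with the genus of $X_n$ tending to infinity and with exactly $b$ boundary circles. We then have representations $V_n$ without invariants and unit vectors $w_n$ fixed by $G_{S^{(n)}\setminus\alpha_n}$, such that $\|P_{X_n}w_n\|>\epsilon$.

Shrinking $X_n$ preserves this inequality. So we may assume that $X_n$ is made of two pieces joined by a band. The first is a neighborhood of $\alpha_n$ and a nonseparating curve meeting it once. The second has one boundary circle and genus tending to infinity.

Enlarge the first piece, away from the second, to a subsurface of bounded genus that contains $\partial S^{(n)}$ and has one further boundary circle. This can be done with only finitely many topological types. After passing to a subsequence, there are therefore $\alpha\subset X\subset\Sigma_\infty$ as in Lemma \ref{l:onearc} with the following property. For each large $m$, and all $n$ large in terms of $m$, we have compatible embeddings $S_m\subset S^{(n)}$ taking $\partial\Sigma_\infty$ to $\partial S^{(n)}$, taking $\alpha$ to $\alpha_n$, and taking $X\cap S_m$ into $X_n$.

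In the ultraproduct, $w=(w_n)$ is fixed by $G_{\Sigma_\infty\setminus\alpha}$, and $\|P_Xw\|\ge\epsilon$. By Lemma \ref{l:onearc}, $\|P_{S_{m'}}w\|\ge\epsilon$ for every $m'$. For large $m'$ the group $\Mod(S_{m'})$ has property (T), so $P_{S_{m'}}$ commutes with ultraproducts. This contradicts Proposition \ref{p:nested}.
\end{proof}

\section{Two exact complexes}\label{s:complexes}

Use the notation of \S\ref{s:chains}, allowing $\tau=\emptyset$, and put $\Pi_\tau=P_{S_\tau}$. We write $c\tau$ for a simplex obtained from $\tau$ by adding a new first vertex $c$. The group $G_\tau$ is transitive on the choices of $c$. Fix $k$ and a small $\epsilon>0$. Our estimates concern simplices with at most $k+2$ vertices, and we take the genus of $S$ large in terms of $k$, $b$ and $\epsilon$.

Let $q_\tau$ be an equivariant family of orthogonal projections of $V$, with $q_\emptyset=1$, that decreases as $\tau$ grows. For $p\ge-1$, define
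\[\cK^p=\prod_{\dim\tau=p}q_\tau V,\qquad(d\phi)(\tau)=\sum_i(-1)^iq_\tau\phi(\partial_i\tau).\]
Let $\cR^p\cong(q_\tau V)^{G_\tau}$ be the Hilbert space of $\Mod(S)$-invariants of $\cK^p$. Define $h\colon\cR^{p+1}\to\cR^p$ by $(h\phi)(\tau)=\Pi_\tau\phi(c\tau)$. Then
\begin{equation}\label{e:homotopy}
((hd+dh)\phi)(\tau)=\Pi_\tau q_{c\tau}\phi(\tau)+\sum_i(-1)^i\left(q_\tau\Pi_{\partial_i\tau}-\Pi_\tau q_{c\tau}\right)\phi(c\,\partial_i\tau).
\end{equation}
If $\re\ip{(hd+dh)\phi,\phi}\ge\frac14\|\phi\|^2$ on $\cR^p$, then $dh$ is invertible on the Hilbert space of $p$-cocycles. In that case $\cR^\bullet$ is exact in degree $p$.

\subsection{The constant system}

\begin{lemma}\label{l:constant}
If every $q_\tau$ equals $1$, then $\cR^\bullet$ is exact in degrees $0,\dots,k$.
\end{lemma}
\begin{proof}
Removing a tethered chain amounts to cutting along two arcs. So Proposition \ref{p:angle} gives
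\begin{equation}\label{e:one}
\|\Pi_\tau\Pi_{c\,\partial_i\tau}-\Pi_{\partial_i\tau}\|\le\epsilon.
\end{equation}
By \eqref{e:homotopy}, the operator $hd+dh$ is within $(k+1)\epsilon$ of the identity.
\end{proof}

\subsection{The crossing system}\label{s:crossing}
Now let $S=S_M\subset\Sigma_\infty$, with $J$ in its outer boundary, and let $V$ be a unitary representation of $G$. Put $R=\Sigma_\infty\setminus S$. For $\tau\ne\emptyset$, define
\[E_\tau=P_{R\cup\Theta_\tau},\qquad Q_\tau=\prod_{c\in\tau}(1-E_c),\qquad U_\tau=P_{\Sigma_\infty\setminus\Theta_\tau},\qquad q_\tau=Q_\tau(1-U_\tau).\]
By Proposition \ref{p:commute}, the $E_c$ with $c\in\tau$ commute with each other and with $U_\tau$, and their product is $E_\tau$. So the $q_\tau$ are projections, and they decrease as $\tau$ grows. Informally, $q_\tau V$ consists of the vectors that cross every chain of $\tau$ but are not supported on $\Theta_\tau$.

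\begin{lemma}\label{l:half}
If $\tau\ne\emptyset$, $\Pi_\tau w=w$ and $U_\tau w=0$, then $\ip{Q_cw,w}\ge(\frac12-\epsilon)\|w\|^2$.
\end{lemma}
\begin{proof}
Consider nonseparating arcs $\alpha\subset S_\tau$ with both ends on the part of $J$ before $\tau$. Put $Q_\alpha=1-P_{R\cup\alpha}$, where $\alpha$ is thickened to a band. These arcs form one $G_\tau$-orbit, so $D=\Pi_\tau Q_\alpha\Pi_\tau$ is independent of $\alpha$.

The torus $\Theta_c$ contains three disjoint such arcs $\alpha_1,\alpha_2,\alpha_3$, any two of which fill it. The projections $Q_i=Q_{\alpha_i}$ commute, and $Q_1\le Q_c=1-(1-Q_2)(1-Q_3)$. Hence $Q_1\le Q_1Q_2+Q_1Q_3$.

If $\Pi_\tau v=v$, then $Q_iv$ is fixed by $G_{S_\tau\setminus\alpha_i}$ and has squared norm $\ip{Dv,v}$. By Proposition \ref{p:angle},
\[\ip{Dv,v}\le\ip{Q_1v,Q_2v}+\ip{Q_1v,Q_3v}\le2\|Dv\|^2+2\epsilon\ip{Dv,v}.\]
So the spectrum of $D$ lies in $\{0\}\cup[\frac12-\epsilon,1]$.

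If $\Pi_\tau v=v$ and $Dv=0$, then every $Q_\alpha$ kills $v$. Taking disjoint arcs that fill $S_\tau$ and applying Proposition \ref{p:commute}, we get $U_\tau v=v$. Thus $w$ is orthogonal to $\ker D$, and $\ip{Q_cw,w}\ge\ip{Dw,w}\ge(\frac12-\epsilon)\|w\|^2$.
\end{proof}

\begin{lemma}\label{l:crossing}
For the crossing system, $\cR^\bullet$ is exact in degrees $0,\dots,k$.
\end{lemma}
\begin{proof}
Let $\tau\neq\emptyset$. Apply Proposition \ref{p:angle} to $S_\tau\subset S_n\setminus\Theta_\tau$ and let $n\to\infty$. This gives $\|\Pi_\tau U_{c\tau}-U_\tau\|\le\epsilon$. Since $U_\tau\le\Pi_\tau$ and $\Pi_\tau$ commutes with $Q_\tau$, we obtain
\[\|\Pi_\tau q_{c\tau}-q_\tau\Pi_\tau Q_c\|\le\epsilon.\]
The vector $\phi(c\,\partial_i\tau)$ is fixed by both $Q_c$ and $\Pi_{c\,\partial_i\tau}$. By \eqref{e:one}, each term of the sum in \eqref{e:homotopy} therefore has norm at most $2\epsilon\|\phi\|$. By Lemma \ref{l:half}, the inner product of the first term with $\phi(\tau)$ has real part at least $(\frac12-2\epsilon)\|\phi\|^2$.
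\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:final}

By Lemma \ref{l:decorations}, we may assume that $p=0$ and $b\ge1$. We induct on $k$, for all $b$ at once. Theorem \ref{t:T} and the Delorme--Guichardet theorem give the case $k=1$, so let $k\ge2$.

For $S$ of large genus, the inductive hypothesis and Harer stability give
\begin{equation}\label{e:rows}
\HH^q(G_\tau;q_\tau V)=\HH^q(\Mod(S);\C)\otimes\cR^p\qquad(q<k,\ p=\dim\tau\le k+1).
\end{equation}
For $q=k$, the right side is a direct summand of the left. These identifications respect the differentials.

\subsection{Restricting to bounded genus}
For a compact surface $X$ of large genus, put
\[\HH_0^k(X;V)=\HH^k(\Mod(X);(1-P_X)V).\]
For $X'\subset X$, restriction followed by projection gives a map $\HH_0^k(X;V)\to\HH_0^k(X';V)$. Compute these groups with fixed free resolutions of finite type, so that the cochains form Hilbert spaces.

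The differential on $(k-1)$-cochains is bounded below on the complement of its kernel, uniformly in $V$. Otherwise an ultraproduct would contain a nonzero $(k-1)$-cocycle orthogonal to all coboundaries. This ultraproduct has no invariants by property (T), so we would contradict $(T_{k-1})$.

It follows that each class in $\HH_0^k(X;V)$ has a unique harmonic representative, meaning one orthogonal to the coboundaries. We use it to define the norm of the class. Taking limits of harmonic representatives embeds the ultraproduct of the spaces $\HH_0^k(X;V_n)$ isometrically in $\HH_0^k$ of the ultraproduct. By the uniform bound, these embeddings commute with restriction.

\begin{lemma}\label{l:inject}
For all large $m$, the following holds. Let $S=\Sigma_g^b$ with $g\ge m$, and let $S_\tau$ have genus $m$. Then $\HH_0^k(S;V)\to\HH_0^k(S_\tau;V)$ is injective. For fixed $g$, it is bounded below uniformly in $V$.
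\end{lemma}
\begin{proof}
We may assume that $V$ has no invariants. By \eqref{e:rows} and Lemma \ref{l:constant}, the spectral sequence \eqref{e:ss} has $E_2^{p,k-p}=0$ for $p\ge1$. So removing one tethered chain is injective on $\HH^k(-;V)$. Repeating this, restriction from $S$ to $S_{c\tau}$ is injective.

Suppose a class maps to zero in $\HH_0^k(S_\tau;V)$. Its restriction to $G_\tau$ is then $\sum\kappa_i\otimes v_i$, where the $\kappa_i$ form a basis of the stable cohomology and $G_\tau$ fixes the $v_i$. Restricting further to $G_{c\tau}$ and using $(\clubsuit)$, we see that $G_{\Theta_{c\tau}}$ also fixes the $v_i$. Together $G_\tau$ and $G_{\Theta_{c\tau}}$ contain a standard set of twist generators of $\Mod(S)$ \cite[\S4.4]{FM}. So the $v_i$ are zero, and so is the class.

If the lower bound were not uniform, an ultraproduct would contradict injectivity.
\end{proof}

\subsection{Classes that do not cross}
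Fix $m$ for which Lemma \ref{l:inject} holds with both $b$ and $b+1$ boundary circles, and put $A=S_m$. Call a cohomology class \emph{constant} if it comes from the invariant vectors of the coefficients.

\begin{proposition}\label{p:vanish}
Let $S=S_M$ with $M$ large. Let $V$ be a unitary representation of $G$, and let $u\in\HH^k(G_S;V)$. Suppose that for a tethered chain $c$, the image of $u$ in $\HH^k(G_c;Q_cV)$ is constant. Then the image of $u$ in $\HH^k(G_A;P_{A^c}V)$ is constant.
\end{proposition}
\begin{proof}
We may assume that $V^G=0$. Let $\cK=(\cK^0\to\cK^1\to\cdots)$ be the complex of the crossing system. It receives a map from $V=\cK^{-1}$.

\step{1}{After subtracting a constant class, $u$ maps to zero in $\mathbb H^k(G_S;\cK)$.}
By Shapiro's lemma, the hypercohomology spectral sequence has $E_1^{p,q}=\HH^q(G_\tau;q_\tau V)$. By \eqref{e:rows} and Lemma \ref{l:crossing}, $E_2^{p,k-p}=0$ for $p\ge1$. So $\mathbb H^k(G_S;\cK)$ injects into $E_1^{0,k}$. By hypothesis, the image of $u$ there is a cocycle in $\HH^k(G_S;\C)\otimes\cR^0$. By exactness in degree $0$, it is also the image of a class in $\HH^k(G_S;\C)\otimes V^{G_S}$. Subtract this class.

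\step{2}{Filling systems give simplices $\rho$ with $P_{A^c}E_\rho=P_{A^c}U_\rho=0$.}
For each port $p$, choose in $S\setminus A$ an arc $\beta_p$ joining its two points, a curve $d_p$ crossing $\beta_p$ once, and a tether from $d_p$ to $J$. For large $M$ we can make all of these otherwise disjoint, with connected complement in $S\setminus A$.

An arc $\alpha\subset A$ with port $p$ now determines the tethered chain $(\alpha\cup\beta_p,d_p)$. In this way each $\rho\in\cF$ becomes a simplex, equivariantly for $G_A$. Let $Y$ be either $R\cup\Theta_\rho$ or $\Sigma_\infty\setminus\Theta_\rho$. In both cases $A^c\cap Y$ is connected, and the complement of $A^c\cup Y$ consists of discs and boundary collars. So $P_{A^c}P_Y=0$ by Proposition \ref{p:commute}.

\step{3}{The image of $u$ in $\HH^k(G_A;P_{A^c}V)$ is zero.}
For a simplex $\sigma=(\rho_0\subset\dots\subset\rho_s)$ of $|\cF|$, put
\[\cK_\sigma^p=\bigoplus_{\tau\subset\rho_0,\ \dim\tau=p}Q_\tau(1-U_{\rho_s})V,\qquad\mathcal L_\sigma=(1-E_{\rho_0})(1-U_{\rho_s})V.\]
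Orthogonal projection makes these into equivariant coefficient systems on $|\cF|$. The complex $\cK_\sigma^0\to\cK_\sigma^1\to\cdots$ is a resolution of $\mathcal L_\sigma$. Indeed, split it into joint eigenspaces of the commuting projections $Q_c$ with $c\in\rho_0$. On each eigenspace it is the cochain complex of the simplex spanned by those $c$ with $Q_c=1$.

We thus have a commutative square of complexes of $G_A$-modules
\[\begin{array}{ccc}V&\longrightarrow&\cK\\ \downarrow&&\downarrow\\ C^\bullet(|\cF|;\mathcal L_\sigma)&\longrightarrow&C^\bullet(|\cF|;\cK_\sigma)\end{array}\]
whose bottom arrow is a quasi-isomorphism. By Step 1, $u$ maps to zero in the equivariant cohomology $\HH^k_{G_A}(|\cF|;\mathcal L_\sigma)$.

By Step 2, every $\mathcal L_\sigma$ contains $P_{A^c}V$. Projecting onto this subspace, we see that $P_{A^c}u$ pulls back to zero in $\HH^k_{G_A}(|\cF|;P_{A^c}V)$. This pullback is injective by Lemma \ref{l:filling}.
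\end{proof}

\subsection{Completing the induction}
\begin{proof}[Proof of Theorem \ref{A}]
Suppose there are $g_n\to\infty$, unitary representations $V_n$ of $\Mod_{g_n}^b$ without invariants, and nonzero classes $u_n\in\HH^k(\Mod_{g_n}^b;V_n)$.

Up to a change of coordinates, $A\subset\Sigma_{g_n}^b$ contains the genus $m$ subsurface of Lemma \ref{l:inject}. So the image of $u_n$ in $\HH_0^k(A;V_n)$ is nonzero. Normalize it to have norm $1$. By the same lemma applied to $A\subset S_M$, the images in $\HH_0^k(S_M;V_n)$ are bounded for each fixed $M$.

Let $V$ be the ultraproduct of the $V_n$. It is a unitary representation of $G$. We obtain compatible classes $u_{S_M}\in\HH_0^k(S_M;V)$ for all $M\ge m$, with $u_A\ne0$.

Fix $S=S_M$ as in Proposition \ref{p:vanish}. For $X=A$ or $X=S_c$, let $u_X\in\HH_0^k(X;V)$ be the image of $u_S$. This class comes from every larger member of the exhaustion. So by $(\clubsuit)$, the whole centralizer of $G_X$ in $G$ fixes its harmonic representative.

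For $X=S_c$, this centralizer contains $G_{R\cup\Theta_c}$, so $Q_cu_X=0$. Thus $u_S$ satisfies the hypothesis of Proposition \ref{p:vanish}, and we conclude that $P_{A^c}u_A=0$. For $X=A$, the centralizer contains $G_{A^c}$, so $P_{A^c}u_A=u_A$. Hence $u_A=0$, a contradiction.
\end{proof}

\end{document}
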